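\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[2]{\medskip\noindent\textit{\textbf{Step #1:} #2}}

\title{Regularizing Effect for Entropy Solutions of $2\times2$ Systems of Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that bounded entropy solutions of genuinely nonlinear $2\times2$ systems with separated characteristic speeds gain a full derivative, up to a logarithm. Whatever their size, their $L^1$ modulus of continuity is locally $O(h\log(1/h))$. This covers isentropic gas dynamics away from vacuum. The main step shows that a solution with small entropy dissipation in a square has bounded variation in a smaller square. Consequently, the Glimm--Lax decay of the total variation holds for every entropy solution with data of small oscillation and, after a finite time, for every periodic entropy solution.
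\end{abstract}

\section{Introduction}

\subsection{Brief overview for regularizing effects}

This paper is about the \textbf{regularizing effect} for genuinely nonlinear systems of two conservation laws,
\begin{equation}\label{system}
\partial_tU+\partial_xf(U)=0,\qquad U(t,x)\in\R^2,\quad (t,x)\in\R^2 .
\end{equation}
The main example is isentropic gas dynamics. We ask how smooth $U$ must be if it is only known to be bounded and to satisfy the entropy inequalities.

The standard tool for this question is velocity averaging, applied to the kinetic formulations of Lions, Perthame and Tadmor for scalar laws \cite{LPT1} and for gas dynamics \cite{LPT2}; see also \cite{JP,PT}. Averaging lemmas use only that the entropy production is a finite measure. In that class one cannot gain more than $1/3$ of a derivative, even for Burgers' equation \cite{DW}, and this exponent is attained \cite{GP}. Jabin, Lin and Tadmor \cite[Section 3]{JLT}, whose commutator method improves the known exponent for measure-valued solutions, single out as a major problem whether true entropy solutions are more regular. They discuss it for scalar laws. We solve it here for systems of two equations, where there is neither a comparison principle nor an $L^1$ contraction.

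For \eqref{system} there are two existence theories with bounded data. Glimm and Lax \cite{GL} constructed, for data of small oscillation, solutions whose total variation decays like $1/t$; see also \cite{BCM}. Compensated compactness \cite{DiPerna} allows large data, but yields solutions that are merely bounded. To our knowledge it was not known whether an arbitrary bounded entropy solution has regularity close to that of the Glimm--Lax solutions, even when its oscillation is small.

\subsection{Comparison method with shifted fronts}

The method is easiest to see for an entropy solution $u$ of Burgers' equation. Let $\psi(t,\cdot)$ be a step function whose jumps we are free to move, and consider $\frac{d}{dt}\int\frac12(u-\psi)^2\,dx$. Let a downward jump of $\psi$, of size $\sigma$, follow a generalized characteristic of $u$, across which $u$ drops by $\tau\ge0$. If $p$ and $p'$ are the left and right values of $u-\psi$, then $p-p'=\tau-\sigma$, and this jump contributes
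\begin{equation}\label{burgers}
-\frac\tau4(p^2+p'^2)+\frac16(p^3-p'^3)
=-\frac{\tau}{12}(p-p')^2-\frac\sigma6(p^2+pp'+p'^2)\le-\frac{\sigma}{12}(p^2+p'^2).
\end{equation}
Upward jumps are cut into pieces of size $\delta$ which move at their own characteristic speeds. Each piece contributes at most $O(\delta^3)$. The pieces spread apart, which gives $\psi$ a $BV$ bound at positive times, and $u$ inherits this bound because it stays close to $\psi$. This argument goes back to Leger \cite{Leger} and to Krupa and Vasseur \cite{KV}.

For systems, Chen, Krupa and Vasseur \cite{CKV} compare a rough solution with a shifted front tracking approximation. They require $\psi$ to have small total variation, whereas regularization has to start from a large one. We replace the usual relative entropy by one built from a separate family of entropies for each Riemann invariant. The leading coupling terms then cancel. We obtain stability with a constant \emph{independent of the total variation of $\psi$}, provided that the amplitude of $\psi$ is small enough. The amplitude of $U$ is not restricted.

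Iterating this estimate from an arbitrarily small scale up to scale one loses only a small power of the ratio of the scales. Any fractional regularity of averaging type pays for this loss, and is thereby upgraded to $BV$.

The main theorems are stated in Section \ref{sec:results}. Section \ref{sec:examples} applies them to decay and to gas dynamics, and Section \ref{sec:proofs} contains the proofs.

\section{Main results}\label{sec:results}

\subsection{The main regularity result}

Let $\cO\subset\R^2$ be bounded, open and convex, let $f$ be smooth near $\overline\cO$, and let $\cK\subset\cO$ be compact and convex. We make three assumptions.
\begin{itemize}
\item[(H1)] There are Riemann invariants $(w,z)$ which form smooth global coordinates near $\overline\cO$, with $\nabla w\,Df=\lambda_1\nabla w$ and $\nabla z\,Df=\lambda_2\nabla z$.
\item[(H2)] As functions of $(w,z)$, the speeds extend smoothly to a closed rectangle $\mathcal R$ containing the image of $\overline\cO$, and on $\mathcal R$
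\[
\lambda_1<0<\lambda_2,\qquad \partial_w\lambda_1>0,\qquad\partial_z\lambda_2>0 .
\]
\item[(H3)] There is a smooth entropy $\eta_*$ with positive definite Hessian on $\overline\cO$.
\end{itemize}
An entropy pair is a pair $(\eta,q)$ in $C^2(\overline\cO)$ with $\nabla q=\nabla\eta\,Df$.

\begin{definition}
An \textbf{entropy solution} in an open set $\Omega\subset\R^2$ is a measurable map $U:\Omega\to\cK$ such that $\mu_\eta:=\partial_t\eta(U)+\partial_xq(U)\le0$ for every entropy pair with $\eta$ convex. Its \textbf{dissipation} is the measure $\mu=-\mu_{\eta_*}\ge0$.
\end{definition}

We write $Q_r(X)=X+(-r,r)^2$ and $Q_r=Q_r(0)$. Constants $c,C>0$ depend only on the system and on $\cK$, unless stated otherwise.

\begin{theorem}\label{thm:main}
Assume (H1)--(H3). Every entropy solution in $Q_2$ satisfies
\[
\int_{Q_1}|U(X+h)-U(X)|\,dX\le C|h|\log\frac1{|h|},\qquad h\in\R^2,\quad 0<|h|\le\tfrac12 .
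\]
In particular $U\in W^{s,p}_{loc}$ for all $1\le p<\infty$ and $s<1/p$. Moreover, $U$ is locally of bounded variation outside a relatively closed set of locally finite $\mathcal H^1$ measure.
\end{theorem}

This is a consequence of the following local statement.

\begin{theorem}\label{thm:eps}
Assume (H1)--(H3). There is $\eps_*>0$ such that every entropy solution in $Q_r$ with $\mu(Q_r)\le\eps_*r$ satisfies
\[
\TV\big(U(t,\cdot);(-r/2,r/2)\big)\le C\qquad\text{for a.e. }|t|<r/2 .
\]
\end{theorem}

\begin{remark}
The range $s<1/p$ is optimal, since a single shock is not in $W^{1/p,p}_{loc}$. We do not know whether the logarithm is needed. Removing it would give a $BV$ estimate for large data.
\end{remark}

These theorems relate to earlier work as follows.
\begin{itemize}
\item \textit{Kinetic methods.} For gas dynamics with $\gamma=3$, fractional regularity was proved in \cite{LPT2,JP}. It was recently improved in \cite{AMT2} by using the sign of the kinetic measures. Theorem \ref{thm:main} reaches every order below one, for every genuinely nonlinear pressure law, though only away from vacuum.
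\item \textit{Constructed solutions.} The $BV$ bounds of \cite{GL,BCM} concern limits of particular schemes. The uniqueness theorems of \cite{BMV,CFK} assume a decay rate for the total variation. The idea of offsetting a small power loss by a little initial regularity appears in those two papers. Weak--$BV$ uniqueness \cite{CKV} gives regularity when the data already have small total variation.
\item \textit{Qualitative structure.} A Liouville theorem for $2\times2$ systems is due to Ancona, Marconi and Talamini \cite{AMT1}. Strong traces are due to Talamini \cite{Talamini}, and to Vasseur \cite{Vasseur} in the scalar case. We use both facts, and include short proofs of the versions we need (Propositions \ref{prop:liouville} and \ref{prop:trace}).
\end{itemize}

\subsection{On the structural and entropy conditions}

Every smooth, strictly hyperbolic, genuinely nonlinear $2\times2$ system satisfies (H1)--(H3) on a small ball, after a change of frame $x\mapsto x-ct$ \cite{Lax}. The separation of the speeds in (H2) is therefore a restriction only for large oscillations.

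The bound $U\in\cK$ is an assumption. Strong limits of solutions of $\partial_tU+\partial_xf(U)=\nu\,\partial_x^2U$ with values in $\cK$, as $\nu\downarrow0$, are entropy solutions in our sense.

We use the inequalities for all convex entropies. Since $C\|\eta\|_{C^2}\eta_*\pm\eta$ is convex,
\begin{equation}\label{dom}
|\mu_\eta|\le C\|\eta\|_{C^2}\,\mu\qquad\text{for every entropy pair.}
\end{equation}
For $U_0\in\cK$, let $(\eta_0,q_0)$ be obtained from $\eta_*$ by subtracting an affine entropy, so that both functions vanish to second order at $U_0$. Then $\mu_{\eta_0}=-\mu$ and $|q_0|\le C\eta_0$. Integration over a trapezoid gives, for a.e. $t'<t$,
\begin{equation}\label{energy}
\int_I|U(t)-U_0|^2dx+\mu\big((t',t)\times I\big)\le C\int_{I'}|U(t')-U_0|^2dx,
\end{equation}
where $I'$ is the $C(t-t')$-neighborhood of the interval $I$.

\section{Examples of application: decay and isentropic gas dynamics}\label{sec:examples}

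Theorem \ref{thm:eps} is scale invariant, so it also describes large times.

\begin{corollary}\label{cor:decay}
Assume (H1)--(H3), and let $U$ be an entropy solution in $(0,\infty)\times\R$.
\begin{itemize}
\item[(i)] Suppose $U(t)\to U^{in}$ in $L^1_{loc}$ as $t\to0$, and $\|U^{in}-U_0\|_{L^\infty}\le c$ for some $U_0\in\cK$. Then $\TV(U(t);I)\le C(1+|I|/t)$ for a.e. $t>0$ and every interval $I$.
\item[(ii)] Suppose $U$ is periodic in $x$ with period $p$. Then its total variation over a period is at most $Cp/t$ for a.e. $t\ge Cp$.
\end{itemize}
\end{corollary}

Part (i) is the Glimm--Lax estimate, now for every entropy solution, and with no smallness assumed at positive times. Part (ii) requires no smallness at all. It implies uniform convergence to the mean at the rate $1/t$. Convergence in Lebesgue norms, without a rate, is due to Chen and Frid \cite{CF}.

Now consider isentropic gas dynamics in Lagrangian coordinates,
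\begin{equation}\label{psystem}
\partial_tv-\partial_xu=0,\qquad\partial_tu+\partial_x\mathsf p(v)=0,\qquad \mathsf p'<0<\mathsf p'',
\end{equation}
with $\mathsf p$ smooth on $(0,\infty)$, for instance $\mathsf p(v)=v^{-\gamma}$. Take $w=u+\int^v\sqrt{-\mathsf p'}$ and $z=u-\int^v\sqrt{-\mathsf p'}$. Then $\lambda_2=-\lambda_1=\mathsf c(z-w)$ with $\mathsf c>0$ and $\mathsf c'>0$. Such a function extends from any compact interval to $\R$ with the same two properties. The energy $u^2/2-\int^v\mathsf p$ is a strictly convex entropy. Thus (H1)--(H3) hold whenever $\overline\cO\subset\{v>0\}$.

\begin{corollary}
Theorems \ref{thm:main} and \ref{thm:eps} and Corollary \ref{cor:decay} hold for \eqref{psystem}, for every compact convex set $\cK\subset\{v>0\}$.
\end{corollary}

When the density is bounded above and below, the passage to Eulerian coordinates is bi-Lipschitz and preserves the convex entropy inequalities \cite{Wagner}. The regularity in Theorem \ref{thm:main} therefore holds locally for the isentropic Euler equations as well.

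\section{Proofs}\label{sec:proofs}

We identify a state with its coordinates $(w,z)$. Distances and total variations are measured in these coordinates, with $\TV$ summed over the two components. Convexity always refers to the conserved variables.

The reflection $x\mapsto-x$, $(w,z)\mapsto(-z,-w)$ preserves the assumptions and exchanges the two families. We argue for the first family, and mark the corresponding objects for the second with a tilde.

A time is \emph{regular} if it is a Lebesgue point of $t\mapsto U(t,\cdot)\in L^2$. We write $A\asymp B$ if $A$ equals $B$ times a factor in $[c,C]$.

\subsection{Proof of Theorem \ref{thm:eps}}

\subsubsection{Main proof}

There are three steps. The lemmas are proved afterwards.

\step{1}{Preparations: fractional regularity and flatness.}

\begin{lemma}\label{lem:frac}
Let $U$ be an entropy solution in $Q_1$, and let $r<1$. Then $\mu(Q_r)\le C_r$ and, for $0<\rho\le1$,
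\[
\int_{-r}^r\iint_{|x|,|y|<r,\ |x-y|<\rho}|U(t,x)-U(t,y)|^8\,dx\,dy\,dt\le C_r\rho^2 .
\]
The entropy solutions in any open set form a compact subset of $L^1_{loc}$.
\end{lemma}

\begin{lemma}\label{lem:flat}
Given $\eps_1,L_1>0$, the following holds for all large $R$. If $U$ is an entropy solution in $Q_R$ with $\mu(Q_R)\le1/R$, then there is $U_0\in\cK$ such that $\int_{-L_1}^{L_1}|U(t)-U_0|^2dx\le\eps_1$ at all regular times $t\in[0,1]$.
\end{lemma}

\step{2}{Passing from one scale to a much larger one.}

The next lemma is the core of the paper. What matters is that $L$ and $C_0$ do not depend on $M$.

\begin{lemma}\label{lem:step}
There are $L\ge3$ and $C_0\ge1$ such that for every $M\ge1$ there is $\eps\in(0,1/8)$ with the following property. Let $U$ be an entropy solution near $D=[0,1]\times[-2L,2L]$, with $0$ and $1$ regular times. Suppose that $U_0\in\cK$, $V:[-L,L]\to\R^2$ and $e>0$ satisfy
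\[
\TV(V)\le M,\qquad|V-U_0|\le2\eps,\qquad\int_{-L}^L|U(0)-V|^2dx\le e,
\]
\[
e+\mu(D)+\int_{-2}^2|U(1)-U_0|^2dx\le\eps^{10}.
\]
Then there is $V':[-1,1]\to\R^2$ with
\[
\TV(V')\le C_0,\qquad\osc V'\le\eps,\qquad\int_{-1}^1|U(1)-V'|^2dx\le C_0e .
\]
\end{lemma}

Put $C_1=(L+2)C_0$ and fix an integer $N>C_1^5$. Let $M=(L+2)N(C_0+1)$, and take $\eps$ from Lemma \ref{lem:step}. Let $\eps_1=\eps^{10}/(4N)$, and take $R>\max\{1/\eps_1,2L+2\}$ from Lemma \ref{lem:flat} with $L_1=L+2$. Define
\[
E(t,x,r)=\inf\Big\{\int_{x-r}^{x+r}|U(t)-V|^2\ :\ \TV(V)\le C_0,\ \osc V\le\eps\Big\}.
\]
We claim that if $t$ and $t+T$ are regular and $\mu(Q_{RT}(t,x))\le T/R$, then
\begin{equation}\label{recursion}
E(t+T,x,T)\le C_0\sum_{\substack{x'\in x+(2T/N)\Z\\|x'-x|\le(L+1)T}}E(t,x',T/N).
\end{equation}

By translation and scaling we may take $t=x=0$ and $T=1$. The intervals on the right do not overlap, cover $[-L,L]$, and lie in $[-L-2,L+2]$. There are at most $(L+2)N$ of them. With the constant $U_0$ of Lemma \ref{lem:flat} as a competitor, the sum is at most $\eps_1$.

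Let $e\le2\eps_1$ be any number larger than the sum, and choose competitors with total error at most $e$. Each satisfies $\int|V-U_0|^2\le6\eps_1$ on an interval of length $2/N$. Hence it comes within $\eps$ of $U_0$ somewhere, and stays within $2\eps$ everywhere. Glued together, the competitors have total variation at most $M$. Lemma \ref{lem:step} applies and gives \eqref{recursion}.

\step{3}{Iteration.}

By scaling, let $r=1$. Set $r_0=1/(20R)$. Call a regular time $t_*\in(-3/4,3/4)$ \emph{good} if, for some constant $C(t_*)$ and all $0<\rho\le1$,
\begin{gather}
\mu\big(Q_1\cap\{|t-t_*|<\rho\}\big)\le\frac{\rho}{2R^2},\label{good1}\\
\frac1\rho\iint_{|x|,|y|<3/4,\ |x-y|<\rho}|U(t_*,x)-U(t_*,y)|^2\,dx\,dy\le C(t_*)\rho^{1/5}.\label{good2}
\end{gather}
By the Hardy--Littlewood inequality, \eqref{good1} fails on a set of measure at most $CR^2\eps_*$. We choose $\eps_*$ so that this is less than $r_0/8$. By Lemma \ref{lem:frac} and H\"older's inequality, the left side of \eqref{good2} has time integral at most $C\rho^{1/4}$. Summing over dyadic $\rho$ shows that \eqref{good2} holds for a.e. $t_*$. Hence finitely many intervals $[t_*+r_0/2,t_*+r_0]$, with $t_*$ good, cover $(-1/2,1/2)$.

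Fix one of them, and a point $|x_*|\le1/2$. For a.e. $t$ in this interval, all the times $t_*+\vartheta(t-t_*)$ with rational $\vartheta\in[0,1]$ are regular. Fix such a $t$ in $(-1/2,1/2)$. Given $n\ge1$, define
\[
T_k=N^{-k}T_0,\qquad t_n=t_*,\qquad t_k=t_{k+1}+T_k\quad(0\le k<n),
\]
with $T_0$ chosen so that $t_0=t$. Then $r_0/4\le T_0\le r_0$, all $t_k$ are regular, and $t_{k+1}-t_*\le T_k$.

Let $\Sigma_k$ be the sum of $E(t_k,x,T_k)$ over the points $x\in x_*+2T_k\Z$ with $|x-x_*|\le(L+1)\sum_{j<k}T_j$. For these $x$, the square $Q_{RT_k}(t_{k+1},x)$ lies in $Q_{3/4}$, and by \eqref{good1} its $\mu$-measure is at most $T_k/R$. So \eqref{recursion} applies. Each $x'$ is used for at most $L+2$ points $x$, which gives $\Sigma_k\le C_1\Sigma_{k+1}$.

Constant competitors and \eqref{good2} give $\Sigma_n\le C\,C(t_*)N^{-n/5}$. Therefore
\[
E(t,x_*,T_0)=\Sigma_0\le C\,C(t_*)\big(C_1N^{-1/5}\big)^n\longrightarrow0\qquad\text{as }n\to\infty .
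\]
By lower semicontinuity, $U(t)$ has total variation at most $C_0$ on $(x_*-r_0/4,x_*+r_0/4)$. A fixed number of these intervals cover $(-1/2,1/2)$, and the theorem follows. \qed

\subsubsection{Proof of Lemma \ref{lem:frac}}

We first construct the entropies used throughout. They combine Lax's exponential entropies \cite{Lax} with the kinetic ones of \cite{PT}. In Riemann coordinates, entropy pairs are the solutions of
\begin{equation}\label{entropyeq}
\partial_wq=\lambda_1\partial_w\eta,\qquad\partial_zq=\lambda_2\partial_z\eta .
\end{equation}
Eliminating $q$ gives a linear equation with principal part $\partial_w\partial_z\eta$. For such equations, the Goursat problem with compatible smooth data on one horizontal and one vertical line has a unique smooth solution on a rectangle, which depends smoothly on parameters. Put $\ell=\partial_w\lambda_1>0$.

\begin{proposition}\label{prop:entropies}
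For large $K$ and $j=1,\dots,4$ there are entropy pairs $(\eta^j_\xi,q^j_\xi)$ on $\mathcal R$, smooth in $(\xi,w,z)$ for $\xi$ in the range of $w$, such that $q^j_\xi=v^j_\xi\eta^j_\xi$ and
\begin{equation}\label{velocities}
\eta^j_\xi=\frac{\alpha}{\ell}\,\partial_w\big[\sinh^jK(w-\xi)\big]\,(1+O(\theta)),\qquad
v^j_\xi=\lambda_1-\frac{\ell\theta}{j}(1+O(\theta)).
\end{equation}
Here $\theta=K^{-1}\tanh K(w-\xi)$. The smooth function $\alpha(w,z)>0$ and the implied constants do not depend on $K$.
\end{proposition}

\begin{proof}
Given $P$, set $\eta=\partial_wP/\ell$ and $q=\lambda_1\eta-P$. The first equation in \eqref{entropyeq} holds. The second becomes $P_{wz}=\mathsf aP_w+\mathsf bP_z$, with smooth coefficients.

Fix $z_*$ and put $\alpha=\exp\int_{z_*}^z\mathsf a\,dz$. Let $\Gamma(w,z;\zeta)$ be the solution equal to $1$ on $z=z_*$ and to $\alpha$ on $w=\zeta$. With $\Phi(w)=\sinh^jK(w-\xi)$, direct differentiation shows that
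\[
P^j_\xi=\int_\xi^w\Gamma(w,z;\zeta)\,\Phi'(\zeta)\,d\zeta
\]
is also a solution. Between $\xi$ and $w$, the function $\Phi'$ has one sign and $|\Phi|\le|\theta||\Phi'|$. Hence
\[
P^j_\xi=\alpha\Phi+O\Big(\Big|\int_\xi^w\Phi\Big|\Big)=\alpha\Phi(1+O(\theta)),\qquad
\partial_wP^j_\xi=\alpha\Phi'+O(|\Phi|)=\alpha\Phi'(1+O(\theta)).
\]
Since $\Phi(w)=\theta\Phi'(w)/j$, this gives \eqref{velocities}.
\end{proof}

Fix compact intervals $S_1\subset(-\infty,0)$ and $S_2\subset(0,\infty)$ whose interiors contain the ranges of $\lambda_1$ and $\lambda_2$. Fix $K$ so large that the terms $O(\theta)$ are at most $1/10$ in absolute value, and that the $v^j_\xi$ stay in a compact subset of the interior of $S_1$. Then
\[
\theta\asymp w-\xi,\qquad\eta^j_\xi\asymp(w-\xi)^{j-1},\qquad P^j_\xi=\lambda_1\eta^j_\xi-q^j_\xi\asymp(w-\xi)^j .
\]
Likewise we have entropies $\tilde\eta^j_\xi\asymp(z-\xi)^{j-1}$ with velocities in $S_2$. The functions
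\[
A_\xi=-\eta^4_\xi\one_{w<\xi}\ge0,\qquad B_\xi=\eta^4_\xi\one_{w>\xi}\ge0
\]
are $C^2$ entropies, with fluxes $v^4_\xi A_\xi$ and $v^4_\xi B_\xi$.

We now prove the lemma. The bound on $\mu$ follows by testing its definition with a cutoff. For the second bound we differentiate a quadratic functional with an odd kernel, as in \cite{GP,JLT}.

Fix $\xi$, write $(g,h)=(\eta^1_\xi,q^1_\xi)(U)$, and let $0\le\chi\in C_c^\infty(Q_1)$ equal $1$ on $Q_r$. With $\Pi(Y)=-\operatorname{sgn}(Y)(1-|Y|/\rho)_+$, set
\[
\mathcal I(t)=\iint\Pi(Y)\,(\chi A_\xi)(t,x)\,(\chi B_\xi)(t,y)\,dx\,dy,\qquad Y=\int_x^yg(t,x')\,dx'\asymp y-x .
\]
We have $\partial_tY=h(x)-h(y)+\int_x^y\mu_g$. Differentiate $\mathcal I$, and integrate by parts on $\{x<y\}$ and on $\{x>y\}$. The diagonal terms vanish because $A_\xi B_\xi=0$. By \eqref{dom}, the terms containing an entropy production or a derivative of $\chi$ have time integral $O(\rho)$. As $\int\mathcal I'\,dt=0$, what remains is
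\[
\frac1\rho\iiint_{|Y|<\rho}(\chi A_\xi)(x)(\chi B_\xi)(y)\Big[\big(g(v^4_\xi-v^1_\xi)\big)(y)-\big(g(v^4_\xi-v^1_\xi)\big)(x)\Big]dx\,dy\,dt\le C_r\rho .
\]
To justify the computation, mollify the three entropy pairs in $(t,x)$ and use dominated convergence.

By \eqref{velocities}, $v^4_\xi-v^1_\xi\asymp w-\xi$. So the bracket is at least $c(w(y)-w(x))$ when $w(x)<\xi<w(y)$. Integration in $\xi$ produces $c(w(y)-w(x))_+^8$, and the estimate follows. Compactness follows from this estimate and \eqref{system}, since spatial mollifications of the conserved variables are uniformly Lipschitz. \qed

\subsubsection{Proof of Lemma \ref{lem:flat}}

\begin{proposition}\label{prop:liouville}
An entropy solution in $\R^2$ with $\mu=0$ is constant.
\end{proposition}

\begin{proof}
Suppose that $w$ is not constant. Choose $\xi_-<\xi<\xi_+$ strictly between its essential bounds. By \eqref{dom}, every pair $(\eta,q)(U)$ has a Lipschitz \emph{potential}, with differential $\eta\,dx-q\,dt$. Let $\cA$, $\cB$ and $y$ be the potentials of $A_{\xi_-}$, $B_{\xi_+}$ and $\eta^1_\xi$.

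The coordinates $(t,y)$ are bi-Lipschitz. In them, \eqref{velocities} gives
\[
0\le c\,\partial_y\cA\le\partial_t\cA\le C\partial_y\cA,\qquad0\le c\,\partial_y\cB\le-\partial_t\cB\le C\partial_y\cB,
\]
with $c$ depending on the three levels. In particular, $\cA(0,\cdot)$ and $\cB(0,\cdot)$ are nondecreasing and not constant.

Choose $y_0$ and a smooth nondecreasing function $k$ such that $k(\cB(0,y))$ is $0$ for $y\le-y_0$ and $1$ for $y\ge y_0$. Then $\pi_t=\partial_y[k(\cB(t,y))]\,dy$ is a compactly supported probability measure. For $t>0$, $\pi_t$ is carried by $\{y\ge ct-y_0\}$ and $\pi_{-t}$ by $\{y\le y_0-ct\}$.

At almost every point one of $\nabla\cA$, $\nabla\cB$ vanishes. By Stokes' formula, $\int\cA\,d\pi_t$ is therefore independent of $t$. Thus for all $t>0$
\[
\cA(0,ct-y_0)\le\int\cA(t,\cdot)\,d\pi_t=\int\cA(-t,\cdot)\,d\pi_{-t}\le\cA(0,y_0-ct).
\]
This forces $\cA(0,\cdot)$ to be constant, a contradiction.
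\end{proof}

If Lemma \ref{lem:flat} failed along a sequence $R\to\infty$, then by Lemma \ref{lem:frac} and Proposition \ref{prop:liouville} a subsequence of the solutions would converge in $L^2_{loc}$ to a constant $U_0\in\cK$. Averaging \eqref{energy} over $t'\in(-2,-1)$ gives a contradiction. \qed

\subsubsection{Traces and characteristics}

Before proving Lemma \ref{lem:step} we need curves along which to move the fronts. For a Lipschitz curve $x=\gamma(t)$, let $dt_\gamma$ be the measure $dt$ carried by its graph.

\begin{proposition}\label{prop:trace}
Let $U$ be an entropy solution, and let $s=\dot\gamma\in S_1$ a.e. For a.e. $t$ there are $U^\pm(t)\in\cK$ such that the single jump from $U^-$ to $U^+$ with speed $s$ is an entropy solution. For every entropy pair,
\begin{align}
\dv\big(\one_{x>\gamma}(\eta,q)(U)\big)&=\one_{x\ge\gamma}\,\mu_\eta+(q-s\eta)(U^-)\,dt_\gamma,\label{green}\\
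\one_{x=\gamma}\,\mu_\eta&=\big[(q-s\eta)(U^+)-(q-s\eta)(U^-)\big]dt_\gamma.\label{jump}
\end{align}
\end{proposition}

\begin{proof}
A bounded field whose divergence is a measure has weak normal traces. Here they are the weak-$*$ limits $F^\eta_\pm(t)$, as $r\to0$, of the averages of $(q-s\eta)(U(t,\gamma(t)\pm y))$ over $r<y<2r$. Both formulas hold with $F^\eta_\pm$ in place of $(q-s\eta)(U^\pm)$.

For a.e. $t$, the curve is differentiable at $t$, the time $t$ is a Lebesgue point of $F^\eta_\pm$ for a countable dense set of pairs, and $\mu(Q_r(t,\gamma(t))\setminus\operatorname{graph}\gamma)=o(r)$. Blow up at such a point. By Lemma \ref{lem:frac}, a subsequence converges to an entropy solution $U^\infty=(w,z)$ in $\R^2$. With $\mathbb H=\{x>st\}$,
\begin{equation}\label{halfplane}
\dv\big(\one_{\mathbb H}(\eta,q)(U^\infty)\big)=F^\eta_+\,dt_{\{x=st\}},
\end{equation}
where $F^\eta_+$ is now a constant. By density this holds for all pairs. It suffices to show that $U^\infty$ is constant in $\mathbb H$. The other half plane is treated in the same way.

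Observe first that a locally bounded divergence-free field in $\R^2$, which vanishes outside $\mathbb H$ and has nonnegative components, is zero. Indeed, its potential is constant outside $\mathbb H$, nondecreasing in $x$ and nonincreasing in $t$. As $s<0$, it is constant everywhere.

Fix $\xi$. The entropies $\tilde A_\xi$ and $\tilde B_\xi$ have nonnegative fluxes. Let $a$ and $b$ be their constants in \eqref{halfplane}, and let $\cA$ and $\cB$ be their potentials in $\mathbb H$, vanishing at the origin. If $a=0$, the observation gives $\tilde A_\xi=0$ in $\mathbb H$.

Suppose $a\ne0$. The function $\Theta=b\cA-a\cB$ vanishes on $\partial\mathbb H$, and its gradient is orthogonal to $\tilde B_\xi\,(1,\tilde v^4_\xi)$. So the observation applies to $\one_{\mathbb H}\Theta^2\tilde B_\xi\,(1,\tilde v^4_\xi)$, and $\Theta=0$ a.e. on $\{\tilde B_\xi>0\}$. Almost everywhere on this set we then have $0=\partial_x\Theta=-a\tilde B_\xi$, so the set is null. Thus for each $\xi$, either $z\ge\xi$ a.e. or $z\le\xi$ a.e. in $\mathbb H$. Hence $z$ is a constant $z_1$ there.

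Every smooth function of $w$ is the restriction of an entropy to $z=z_1$. Let $\Delta$ be a finite difference in the direction $(1,s)$. Then \eqref{halfplane} gives, for a.e. $\xi$,
\[
\big(\partial_t+\lambda_1(\xi,z_1)\partial_x\big)\,\Delta\big(\one_{\mathbb H}\one_{w>\xi}\big)=0\quad\text{in }\R^2 .
\]
For all but one $\xi$ we have $\lambda_1(\xi,z_1)\ne s$, so the transport lines leave $\mathbb H$ and $\Delta(\one_{\mathbb H}\one_{w>\xi})=0$. Inside $\mathbb H$, the function $\one_{w>\xi}$ solves the same transport equation. It is therefore invariant in two independent directions, and $w$ is constant.
\end{proof}

We write $\one_{x=\gamma}\,\mu=m\,dt_\gamma$. Recall Lax's description of weak shocks \cite[Chapter 8]{Dafermos}. Let $U^-\ne U^+$ be close and satisfy the Rankine--Hugoniot condition with $s\in S_1$. Then $\tau=w^--w^+$ satisfies $|\tau|\asymp|U^+-U^-|$ and
\begin{equation}\label{lax}
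z^+-z^-=\beta(U^-,\tau),\qquad\lambda_1(U^\pm)-s=\mp\tfrac12\ell(U^-)\tau+O(\tau^2),\qquad m\asymp\tau^3,
\end{equation}
where $\beta$ is $\tau^3$ times a smooth function. In particular $\tau>0$ for admissible jumps. For admissible jumps that are not small, $m\ge c$ by compactness and Proposition \ref{prop:liouville}. Hence, whenever $U^+\ne U^-$,
\begin{equation}\label{jumpbounds}
m\ge c|U^+-U^-|^3,\qquad|\lambda_1(U^-)-s|\le C|U^+-U^-| .
\end{equation}

\begin{proposition}\label{prop:curves}
Let $(g,h)$ be an entropy pair with $g>0$ and $h/g\in S_1$ on $\cK$. From any point there starts a curve with $\dot\gamma\in S_1$, defined as long as it stays in the domain of $U$, such that
\[
|h(U^-)-\dot\gamma\,g(U^-)|\le C\|g\|_{C^2}\,m\qquad\text{a.e.}
\]
For pairs $(g,h+c_i)$ of this kind with $c_1\le\dots\le c_n$, and starting points $x_1\le\dots\le x_n$ at a common time, the curves can be chosen so that $\gamma_1\le\dots\le\gamma_n$.
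\end{proposition}

\begin{proof}
Let $g^\rho,h^\rho,\mu_g^\rho$ be mollifications of $g(U),h(U),\mu_g$ by a nonnegative kernel. Solve $\dot\gamma^\rho=(h^\rho/g^\rho)(t,\gamma^\rho)$, and let $\gamma$ be a uniform limit along a subsequence. The ordering holds for each $\rho$ by ODE comparison, and passes to the limit. For $y>0$ and small $\rho$,
\[
\frac d{dt}\int_{\gamma-y}^{\gamma^\rho}g^\rho\,dx=(h^\rho-\dot\gamma g^\rho)(t,\gamma-y)+\int_{\gamma-y}^{\gamma^\rho}\mu_g^\rho\,dx .
\]
Integrate over a closed time interval $I$ and average over $r<y<2r$. Let $\rho\to0$ and then $r\to0$. We obtain $|\int_IF_-^g\,dt|\le|\mu_g|(\operatorname{graph}\gamma|_I)$, and \eqref{dom} concludes the proof.
\end{proof}

\subsubsection{Proof of Lemma \ref{lem:step}}

In this proof $c$ and $C$ do not depend on $M$. We take $\eps=c_0M^{-3}$, with $c_0$ small enough for all the absorptions below, and we put
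\[
\delta=e^{4/5}\le\eps^8 .
\]

\step{1}{The relative entropy.}

Write $U_0=(w_0,z_0)$ and recall the pair $(\eta_0,q_0)$. Differentiating twice in $w$ turns
\[
\eta_0(w,z_0)=\int_{w_0}^w\phi(\xi)\,\eta^2_\xi(w,z_0)\,d\xi
\]
into an equivalent Volterra equation of the second kind. It has a smooth solution $\phi\asymp1$ for $|\xi-w_0|\le c$. Define $\tilde\phi$ in the same way on the line $w=w_0$.

Since $\eta^2_\xi=q^2_\xi=0$ on $w=\xi$, the integral $\int_{\bar w}^w\phi\,(\eta^2_\xi,q^2_\xi)\,d\xi$ is an entropy pair for each $\bar w$. Uniqueness in the Goursat problem gives
\[
\eta_0=\int_{w_0}^w\phi\,\eta^2_\xi\,d\xi+\int_{z_0}^z\tilde\phi\,\tilde\eta^2_\xi\,d\xi
\]
on a square $\mathcal N$ of fixed size around $U_0$. The same identity holds for the fluxes.

Let $\kappa>0$ be a small constant. For a state $\psi=(\bar w,\bar z)$ with $|\psi-U_0|\le5\eps$, and weights $a,\tilde a\in[0,\kappa]$, define on all of $\overline\cO$
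\begin{equation}\label{H}
H=\eta_0-\int_{w_0}^{\bar w}\phi\,\eta^2_\xi\,d\xi-\int_{z_0}^{\bar z}\tilde\phi\,\tilde\eta^2_\xi\,d\xi+a\,\eta^3_{\bar w}+\tilde a\,\tilde\eta^3_{\bar z}.
\end{equation}
Let $J$ be the corresponding flux. On $\mathcal N$ we have
\begin{equation}\label{split}
H=H_1+H_2,\qquad H_1=\int_{\bar w}^w\phi\,\eta^2_\xi\,d\xi+a\eta^3_{\bar w},\qquad H_2=\int_{\bar z}^z\tilde\phi\,\tilde\eta^2_\xi\,d\xi+\tilde a\tilde\eta^3_{\bar z}.
\end{equation}
Here $H_1$ and its flux are smooth multiples of $(w-\bar w)^2$, and $H_2$ and its flux are smooth multiples of $(z-\bar z)^2$. So $H$ and $J$ vanish to second order at $\psi$. Moreover $\|H-\eta_0\|_{C^2}\le C(\eps+\kappa)$, so $H-\frac12\eta_*$ is convex. Therefore
\begin{equation}\label{Hprops}
H\asymp|U-\psi|^2,\qquad|J|\le\Lambda H,\qquad\mu_H\le-\tfrac12\mu .
\end{equation}
We take the constant $\Lambda\ge1$ so that also $S_1\cup S_2\subset[-\Lambda,\Lambda]$, and set $L=\Lambda+2$.

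For $s\in S_1$ let $F=J-sH$. Write $p=w-\bar w$, $y=z-\bar z$ and $u=\lambda_1(U)-s$. Since $q^j_\xi-s\eta^j_\xi=u\eta^j_\xi-P^j_\xi$,
\[
\partial_{\bar w}F=\phi(\bar w)\,\eta^2_{\bar w}\,(s-v^2_{\bar w})+O(\kappa)(p^2+|p||u|).
\]
By \eqref{velocities}, each of $\eta^2_{\bar w}$, $\lambda_1-v^2_{\bar w}$ and $v^2_{\bar w}-v^1_{\bar w}$ is $\asymp p$. For small $\kappa$, Young's inequality gives, for all $U\in\cK$,
\begin{equation}\label{Fw}
cp^2-C|s-\lambda_1(U)|^2\ \le\ \partial_{\bar w}F\ \le\ -cp^2+C|s-v^1_{\bar w}(U)|^2 .
\end{equation}
We also have, using $\tilde v^3_{\bar z}\in S_2$ for the second bound,
\begin{equation}\label{Fz}
|\partial_{\bar z}F|\le C|y|,\qquad\partial_{\tilde a}F\ge cy^2 .
\end{equation}

\step{2}{The shifted fronts.}

We construct a step function $\psi(t,\cdot)$ from an ordered list of fronts, which may share positions. A \emph{1-front} has left and right states with $\psi_R-\psi_L=(\varsigma,b)\in\delta\Z^2$, and its \emph{strength} is $|\varsigma|$. It is of one of two kinds:
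\begin{itemize}
\item a \emph{rarefaction}, with $\varsigma=\delta$, $b=0$ and \emph{defect} $d=0$;
\item a \emph{shock}, with $\varsigma=-\sigma<0$ and defect $d=b-\beta(\psi_L,\sigma)$.
\end{itemize}
The 2-fronts have jumps $(b,\varsigma)$ and are defined by reflection.

To start, round each component of $V$ to a translate of $\delta\Z$. By the coarea formula, some translate does not increase the total variation. Split the jumps into fronts with $|\varsigma|=\delta$ and $b=0$, at distinct nearby points of $(-L,L)$, and extend by constants to $\R$. This gives $\psi(0)$, with total strength at most $M$ and $\int_{-L}^L|U(0)-\psi(0)|^2\le Ce$.

Fronts move along curves from Proposition \ref{prop:curves}. Write $(g,h)=(\eta^1_{w_0},q^1_{w_0})$ and $P=P^1_{w_0}$.
\begin{itemize}
\item A 1-rarefaction uses the pair $(g,h+P(\psi_L))$. Since $P$ increases with $w$, consecutive 1-rarefactions can be kept in order. They may touch.
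\item A 1-shock uses a pair from Proposition \ref{prop:entropies} with $j=1$ and with $K$ replaced by a number so large that $|v^1_\xi-\lambda_1|\le\delta^2$.
\end{itemize}
At times when $U^+=U^-$ we have $m=0$. Together with \eqref{jumpbounds}, this shows that along a 1-shock
\begin{equation}\label{shockspeed}
|s-\lambda_1(U^-)|\le C|U^+-U^-|+\delta^2 .
\end{equation}
The smooth function $(h(U)+P(\psi))/g(U)-v^1_{\bar w}(U)$ vanishes when $U=\psi$ and when $\bar w=w_0$. It is therefore $O(\eps|U-\psi|)$, and along a 1-rarefaction
\begin{equation}\label{rarspeed}
|s-v^1_{\bar w_L}(U^-)|\le C\eps|U^--\psi_L|+Cm .
\end{equation}

We modify the list by three operations.
\begin{itemize}
\item \emph{Emission.} If a front has $|d|\ge3\delta/4$, change its $b$ by $\pm\delta$ so as to reduce $|d|$. Restore the total jump by inserting, at the same position, a front of the other family with $|\varsigma|=\delta$ and $b=0$. It goes to the right of a 1-front, or to the left of a 2-front.
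\item \emph{Crossing.} If a 2-front is followed by a 1-front at the same position, exchange them and keep their jumps.
\item \emph{Merging.} If two consecutive fronts of one family have the same position and at least one is a shock, add their jumps. Delete the front if the sum is zero.
\end{itemize}
Emission has priority. We apply the operations until none is possible, and then restart all curves. Every pair that could next cross or merge is then at a positive distance, so the motion continues for a positive time.

When no emission is possible, all fronts have $|d|<3\delta/4$. In particular $b=0$ whenever $|\beta|\le\delta/4$, so every shock satisfies
\begin{equation}\label{defect}
|b|\le C\sigma^3,\qquad|d|\le\min\{\delta,C\sigma^3\}.
\end{equation}
Thus fronts of strength $\delta$ have $b=0$, and merging always produces a shock or nothing.

Let $\mathfrak e$ be the total strength emitted so far. We claim that
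\begin{equation}\label{emitted}
\mathfrak e\le CM^2\eps^2,\qquad\sum|b|\le\mathfrak e,\qquad|\psi-U_0|\le5\eps .
\end{equation}
Since $CM^2\eps^2+\delta<\eps/4$, by induction on the operations we may assume $\mathfrak e\le\eps/4$.

The bound on $\sum|b|$ is clear from the rules. Next, $\bar w$ equals $\bar w(-\infty)$, plus a partial sum of the $\varsigma$ of the 1-fronts, plus a partial sum of the $b$ of the 2-fronts. Crossing and merging create no new partial sums of the first kind, and an emission changes them by at most $\delta$. So each component of $\psi$ stays within $2\eps+\delta+2\mathfrak e\le3\eps$ of that of $U_0$.

To bound $\mathfrak e$ we follow $\sum|d|$, which is initially at most $CM\delta^2$. Regard a front as a bundle of $|\varsigma|/\delta$ units. When a rarefaction merges with a shock, one unit of each is destroyed. At most $2M/\delta$ units are ever present.
\begin{itemize}
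\item A crossing raises $\sum|d|$ by at most $C\eps^2|\varsigma\varsigma'|$. Two units cross at most once, so the total is at most $CM^2\eps^2$.
\item Merging a rarefaction with a shock changes both $\sum|d|$ and $\sum\sigma^3$ by at most $C\eps^2\delta$. The total is at most $CM\eps^2$.
\item Merging two shocks raises $\sum|d|$ by at most $C\sigma\sigma'(\sigma+\sigma')$, and raises $\sum\sigma^3$ by $3\sigma\sigma'(\sigma+\sigma')$. Now $\sum\sigma^3\le CM\eps^2$, and this sum decreases only in the previous case. So the total is again at most $CM\eps^2$.
\end{itemize}
Each emission lowers $\sum|d|$ by at least $\delta/2-C\delta^3\ge\delta/4$. This proves \eqref{emitted}. It also shows that there are finitely many operations, so $\psi$ is defined for $0\le t\le1$.

Finally we define the weights in \eqref{H}:
\[
a(t,x)=\frac\kappa{3M}\Big(1-\mathfrak e(t)+\!\!\sum_{\substack{\text{2-fronts}\\\text{left of }x}}\!\!|\varsigma|\Big),\qquad
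\tilde a(t,x)=\frac\kappa{3M}\Big(1-\mathfrak e(t)+\!\!\sum_{\substack{\text{1-fronts}\\\text{right of }x}}\!\!|\varsigma|\Big).
\]
They lie in $[0,\kappa]$, and for a.e. $x$ no operation increases them. Across a 1-front, from left to right, $a$ is unchanged and $\tilde a$ drops by $\kappa|\varsigma|/(3M)$.

\step{3}{Stability.}

Consider a 1-front at a time when the traces exist. Let $F_L$ and $F_R$ denote $F$ with the parameters $(\psi,a,\tilde a)$ on its two sides, and put $(p,y)=U^--\psi_L$.

For a rarefaction, the upper bound in \eqref{Fw}, together with \eqref{Fz} and \eqref{rarspeed}, gives
\begin{equation}\label{rarflux}
\begin{split}
F_R(U^-)-F_L(U^-)&\le\delta\Big[-cp^2-\frac cMy^2+C\eps^2(p^2+y^2)+C\delta^2+Cm^2\Big]\\
&\le C\delta^3+C\delta m .
\end{split}
\end{equation}

For a shock we claim that
\begin{equation}\label{shockflux}
\mathcal D:=F_R(U^+)-F_L(U^-)\le CM\delta^{4/3}\sigma .
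\end{equation}
Let $\bar\tau=|U^+-U^-|$. By \eqref{jump}, \eqref{Hprops} and \eqref{jumpbounds}, $F_R(U^+)-F_R(U^-)\le-c\bar\tau^3$. To estimate $F_R(U^-)-F_L(U^-)$, change $\tilde a$, $\bar z$ and $\bar w$ in turn. By \eqref{Fz}, the lower bound in \eqref{Fw}, and \eqref{shockspeed}, this difference is at most
\[
-\frac{c\sigma}My^2+C|b|(|y|+|b|)-c\int_0^\sigma(p+r)^2dr+C\sigma(\bar\tau^2+\delta^4).
\]
Since $|b|\le C\sigma^3$ and $\delta\le\sigma\le C\eps$, Young's inequality yields
\[
\mathcal D\le-c\bar\tau^3-c\sigma\Big(p^2+\sigma^2+\frac{y^2}M\Big)+C\sigma\bar\tau^2 .
\]
Hence $\mathcal D\le0$ unless
\[
\bar\tau\asymp\sigma,\qquad|p|\le C\sigma,\qquad|y|\le C\sqrt M\sigma .
\]

In this remaining case $U^\pm\in\mathcal N$, and \eqref{lax} holds with $\tau\asymp\sigma$. Put $(p',y')=U^+-\psi_R$, so that $p-p'=\tau-\sigma$. Split $F=F_1+F_2$ and $\mathcal D=\mathcal D_1+\mathcal D_2$ according to \eqref{split}.

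Write $H_1=\frac12\varphi\,(w-\bar w)^2$, where $\varphi\asymp1$ is smooth in $(U,\bar w,a)$. By \eqref{entropyeq},
\[
F_1=(\lambda_1-s)H_1-\int_{\bar w}^w\ell H_1\,dw'.
\]
Freeze $\varphi$ and $\ell$ at their values on the left of the front, which changes them by $O(\sigma)$. Then \eqref{lax} and the identity \eqref{burgers} give
\[
\mathcal D_1=\varphi\ell\Big[-\frac\tau4(p^2+p'^2)+\frac16(p^3-p'^3)\Big]+O(\sigma^2)(p^2+p'^2)\le-c\sigma(p^2+p'^2).
\]

Next write $F_2=(z-\bar z)^2\,\Xi$, where $\Xi$ is smooth in $(U,\bar z,\tilde a,s)$. We have $\partial_{\tilde a}\Xi\ge c$. Since $\partial_wF_2=(\lambda_1-s)\partial_wH_2$, we also have $\partial_w\Xi=O(\sigma)$ between $U^-$ and $U^+$. The jumps of $z$ and $\bar z$ are $O(\sigma^3)$. So the jump of $\Xi$ is at most $-c\sigma/M+C\sigma^2\le-c\sigma/(2M)$, and Young's inequality gives
\[
\mathcal D_2\le-\frac{c\sigma}My^2+\frac{CM}\sigma|y'-y|^2 .
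\]
Finally,
\[
|y'-y|=|\beta(U^-,\tau)-\beta(\psi_L,\sigma)-d|\le C\sigma^2(|p|+|p'|+|y|)+|d| .
\]
As $M\sigma$ is small, the last three estimates give $\mathcal D\le CMd^2/\sigma$. By \eqref{defect}, $d^2\le C\delta^{4/3}\sigma^2$, and \eqref{shockflux} follows.

Now evaluate $(H,J)$ at $U(t,x)$, with the parameters $(\psi,a,\tilde a)(t,x)$. Between operations, apply \eqref{green} at each front to the difference of the pairs on its two sides. The entropy productions telescope and leave the production of a single $H$ at each point. A shock touches no other front, and along it we combine this production with the flux term using \eqref{jump}. We obtain
\[
\partial_tH+\partial_xJ\le-\tfrac12\mu'+\sum_{\text{shocks}}CM\delta^{4/3}\sigma\,dt_\gamma+\sum_{\text{rarefactions}}C(\delta^3+\delta m)\,dt_\gamma,
\]
where $\mu'$ is the restriction of $\mu$ to the complement of the shock fronts. Touching fronts are consecutive rarefactions of one family, so by \eqref{emitted} at most $C\eps/\delta$ of them pass through a point. Hence $\sum_{\text{rarefactions}}\delta m\,dt_\gamma\le C\eps\mu'$.

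Integrate over the trapezoid $\mathcal T=\{0<t<1,\ |x|<L-\Lambda t\}$, using $|J|\le\Lambda H$. The integral of $H$ does not jump up at the time of an operation. Indeed, $\psi$ is continuous in $L^1$, the weights do not increase, and each $H$ is a convex entropy. Since $M^2\delta^{4/3}=M^2e^{16/15}\le e$, we conclude that
\begin{equation}\label{stability}
\int_{-2}^2|U(1)-\psi(1)|^2dx+\delta\sum_{\text{rarefactions}}\mu(\mathcal T\cap\operatorname{graph}\gamma)\le Ce .
\end{equation}

\step{4}{Spreading of the rarefactions.}

Let $\gamma_1\le\dots\le\gamma_n$ be the 1-rarefactions that survive from time $0$ to time $1$ and end in $(-2,2)$. They stay in $\mathcal T$. For each $i<n$ we introduce the following quantities.
\begin{itemize}
\item $\psi_i(t)$ is the left state of $\gamma_i$ (also for $i=n$).
\item $k_i(t)$ is the sum of $\varsigma$ over the 1-fronts from $\gamma_i$, included, to $\gamma_{i+1}$, excluded. It changes only by emissions.
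\item $W_i(t)$ is the strength of the 2-fronts between $\gamma_i$ and $\gamma_{i+1}$.
\item $\omega_i$ is the sum of three terms: the strength emitted between these two fronts, the time integral of $\sum|b|$ over the fronts between them, and $\mu(\{0<t<1,\ \gamma_i\le x\le\gamma_{i+1}\})$.
\end{itemize}
By \eqref{emitted} and \eqref{stability},
\begin{equation}\label{omega}
\sum_i\omega_i\le CM^2\eps^2+\mu(D)+Ce/\delta\le CM^2\eps^2 .
\end{equation}

Suppose that $k_i(1)\ge0$, and let $G(t)=\int_{\gamma_i}^{\gamma_{i+1}}g(U)\,dx\asymp\gamma_{i+1}(t)-\gamma_i(t)$. Along $\gamma_i$ we have $(h-sg)(U^-)=-P(\psi_i)+O(m)$. Within $5\eps$ of $U_0$ we have $\partial_wP\asymp1$ and $|\partial_zP|\le C\eps$, because $P$ vanishes on $w=w_0$. So \eqref{green} gives, for a.e. $t$,
\begin{align*}
G(1)-G(t)&\ge\int_t^1\big(P(\psi_{i+1})-P(\psi_i)\big)dt'-C\omega_i\\
&\ge c(1-t)k_i(1)-C\omega_i-C\eps\int_0^1W_i\,dt'.
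\end{align*}
A unit of the second family spends a time at most $C\|G\|_\infty$ between the two curves. The last term is therefore at most $CM\eps\|G\|_\infty\le\frac12\|G\|_\infty$ in size. It follows first that $\|G\|_\infty\le2G(1)+C\omega_i$, and then that
\begin{equation}\label{spread}
k_i(1)\le C\big(\gamma_{i+1}(1)-\gamma_i(1)\big)+C\omega_i .
\end{equation}

We now modify $\bar w(1,\cdot)$. If there is a 1-shock between $\gamma_i$ and $\gamma_{i+1}$ at time $1$, subtract $\delta$ between $\gamma_i$ and the first such shock. This removes the jump of $\gamma_i$ and creates no upward jump. If there is no such shock, then $k_i(1)\ge\delta$, and \eqref{spread} bounds the jump of $\gamma_i$. All other upward jumps come from emitted fronts or from the $b$ of 2-fronts.

The resulting function $\hat w$ satisfies $|\hat w-\bar w(1,\cdot)|\le\delta$. By \eqref{emitted}, \eqref{omega} and \eqref{spread}, its positive variation on any interval $I\subset(-2,2)$ is at most
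\begin{equation}\label{oleinik}
C|I|+CM^2\eps^2 .
\end{equation}
The jump $\delta$ of the last $\gamma_i$ in $I$ is included in the second term.

Define $\hat z$ in the same way and put $V'=(\hat w,\hat z)$. Then $\TV(V')\le C$ by \eqref{oleinik} and \eqref{emitted}, and $\int_{-2}^2|U(1)-V'|^2\le Ce$ by \eqref{stability}. This fixes $C_0$.

It remains to bound the oscillation. We have $\int_{-2}^2|V'-U_0|^2\le C\eps^{10}$. If $|\hat w-w_0|>\eps/4$ at a point of $[-1,1]$, then \eqref{oleinik} gives $|\hat w-w_0|>\eps/8$ on an interval of length $c\eps$ on one side of that point. The integral would then be at least $c\eps^3$, which is impossible. The same holds for $\hat z$, so $\osc V'\le\eps$ on $[-1,1]$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $|h|$ is small. For dyadic $r\le1/8$ let
\[
Z_r=\{X\in Q_1:\ \mu(Q_r(X))>\eps_*r\}.
\]
Since $\mu(Q_{3/2})\le C$, an $r/10$-separated subset of $Z_r$ has at most $C/r$ points. Hence $|Z_r|\le Cr$. For the same reason, $Z_{2r}\setminus Z_r$ is covered by at most $C/r$ squares $Q_{r/4}(X)$ with $X\in Q_1\setminus Z_r$.

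For such a center, Theorem \ref{thm:eps} and \eqref{system} give $|D_{t,x}U|(Q_{r/2}(X))\le Cr$. So if $|h|\le r/4$,
\[
\int_{Z_{2r}\setminus Z_r}|U(X+h)-U(X)|\,dX\le C|h| .
\]
The same bound holds on $Q_1\setminus Z_{1/8}$. Sum over the dyadic $r\ge4|h|$. The remaining set $Z_r$, with $r<8|h|$, has measure at most $C|h|$. This proves the estimate. The Sobolev regularity follows because $U$ is bounded.

The points near which $U$ is not $BV$ form a relatively closed set. By Theorem \ref{thm:eps}, each of them satisfies $\mu(Q_r(X))>\eps_*r$ for all small $r$. Vitali's covering lemma shows that this set has locally finite $\mathcal H^1$ measure. \qed

\subsection{Proof of Corollary \ref{cor:decay}}

In case (i), \eqref{energy} gives $\mu(Q_t(t,x))\le C\|U^{in}-U_0\|_{L^\infty}^2\,t\le\eps_*t$ for all $t>0$ and all $x$. Apply Theorem \ref{thm:eps} and cover $I$.

In case (ii), scale so that $p=1$, and let $\bar\mu(I)=\mu(I\times[0,1))$. The entropy balance over a period gives $\bar\mu((0,\infty))\le C$. Suppose that $T\ge8$ and $\bar\mu((T/2,3T/2))\le\eps_*/4$. Then Theorem \ref{thm:eps} applies in $Q_{T/2}(T,0)$, so the total variation per period is at most $C/T$ for a.e. $t$ with $|t-T|<T/4$.

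Given $T_1\ge8$, this happens for some $T=4^kT_1$ with $k\le C$. At a regular time $t$ near this $T$, the function $U(t)$ is within $C/T_1$ of a constant $U_0\in\cK$. The balance for $\eta_0$ then gives $\bar\mu((t,\infty))\le C/T_1^2$. This is at most $\eps_*/4$ if $T_1$ is a large constant. The condition above therefore holds for every $T\ge C$, which proves (ii). \qed

\end{document}
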